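\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\IP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\DE}{\mathrm E}
\newcommand{\e}{\varepsilon}
\newcommand{\hb}{\hat\beta}
\newcommand{\dd}{\mathrm d}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\sN}{\mathsf N}
\newcommand{\sL}{\mathsf L}
\newcommand{\sR}{\mathsf R}
\newcommand{\sB}{\mathsf B}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
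\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title{Fluctuations of the two-dimensional stochastic heat equation and KPZ equation up to the critical window, for measure-valued initial conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $u_\e$ solve the planar stochastic heat equation with noise mollified at scale $\e$ and of strength $\hb\sqrt{2\pi/\log\e^{-1}}$. Nakajima and Nakashima proved that $F(u_\e)$ has Gaussian fluctuations when $\hb<1$ is fixed, the initial condition is bounded away from $0$ and $\infty$, and $F$ lies in a class containing $\log u$ and $u^p$ for $0<p\le1$.

We extend this theorem to the whole quasi-critical regime $(1-\hb_\e)\log\e^{-1}\to\infty$, to all real powers and more general $F$, and to singular and unbounded initial conditions, with a rate of convergence. We also treat the KPZ equation with narrow wedge initial condition. Inside the critical window we prove that the centered logarithm and every renormalized real power of $u_\e$ converge in law.

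The main tools are a regularity estimate for the polymer endpoint under tilted laws of the noise, and a convexity argument at a well chosen scale.
\end{abstract}

\noindent\textbf{Keywords}: KPZ equation, Stochastic heat equation, Edwards--Wilkinson equation, Quasi-critical regime, Stochastic heat flow.\\
\textbf{AMS 2020 subject classifications}: Primary 60H15. Secondary 60F05, 60K37, 82D60.

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction and Main results}

The KPZ equation driven by a space-time white noise $\xi$ reads
\[
\partial_th=\tfrac12\Delta h+\tfrac12|\nabla h|^2+\beta\xi .
\]
It has no classical meaning. On the line one defines $h=\log u$, with $u$ the solution of the stochastic heat equation (SHE) \cite{BG97}. In the plane the SHE itself has to be regularized. Fix an even probability density $\phi\in C_c^\infty(\R^2)$, put $\phi_\e=\e^{-2}\phi(\cdot/\e)$, and consider the It\^o equation
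\begin{equation}\label{eq:SHE}
\partial_tu_\e=\tfrac12\Delta u_\e+\beta_\e u_\e\,(\phi_\e*\xi),\qquad u_\e(0)=u_0,\qquad
\beta_\e=\hb_\e\sqrt{2\pi/L},\quad L=\log\e^{-1}.
\end{equation}
We write $\rho_t$ and $P_t$ for the kernel and the semigroup of $\frac12\Delta$, and $\bar u(t)=P_tu_0$. The distance to the critical point and the effective noise strength are
\[
\theta=\theta_\e=2\pi\beta_\e^{-2}-L=(\hb_\e^{-2}-1)L,\qquad g=g_\e=\sqrt{2\pi/(\theta\vee1)} .
\]
Thus $g^2=\beta_\e^2/(1-\hb_\e^2)$ when $\theta\ge1$. Let $\mathscr V$ solve the Edwards--Wilkinson equation
\[
\partial_t\mathscr V=\tfrac12\Delta\mathscr V+\bar u\,\xi,\qquad \mathscr V(0)=0 .
\]

Suppose first that $\hb<1$ is fixed. For $u_0\equiv1$, $\log u_\e(t,x)$ converges in law to a Gaussian variable $X_{\hb}$ with variance $-\log(1-\hb^2)$ and $\E e^{X_{\hb}}=1$ \cite[Theorem 2.15]{CSZ17}. Its fluctuations as a field were studied in \cite{CD20,G20,CSZ20}. Nakajima and Nakashima then proved the following.

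\begin{theorem}[{\cite{NN}}]\label{th:NN}
Fix $\hb\in(0,1)$. Let $\log u_0$ be bounded and continuous, and let $F\in C^3((0,\infty))$ satisfy $|F^{(k)}(u)|\le C(u^{-k}+1)$ for $k=1,2,3$. When tested against functions in $C_c^\infty(\R^2)$,
\[
g^{-1}\big(F(u_\e(t,x))-\E F(u_\e(t,x))\big)\Rightarrow
\E\big[F'(e^{X_{\hb}}\bar u(t,x))e^{X_{\hb}}\big]\,\mathscr V(t,x).
\]
Finitely many such variables, with different $t,F,u_0,\hb$, have a jointly Gaussian limit.
\end{theorem}

Two regimes closer to the critical point have since been studied:
\begin{align}
&\varliminf_{\e\to0}\hb_\e>0\quad\text{and}\quad\theta_\e\to\infty,\tag{Q}\label{Q}\\
&\hb_\e^2=1+\vartheta/L\quad\text{for a fixed }\vartheta\in\R.\tag{C}\label{C}
\end{align}
Condition \eqref{Q} covers every fixed $\hb\in(0,1)$ as well as the \emph{quasi-critical regime}, where $\hb_\e\to1$. In that regime Caravenna, Cottini and Rossi \cite{CCR} proved Gaussian fluctuations for lattice partition functions, which corresponds to $F(u)=u$ and $u_0\equiv1$.

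Condition \eqref{C} is the \emph{critical window}, where $u_\e$ converges to the stochastic heat flow (SHF) \cite{CSZ23,T}. The recent paper \cite{BCC} constructs the critical KPZ process. It treats $F=\log$ for Gaussian lattice polymers and for the smoothed SHF, with $\log u_0$ bounded and continuous. The analogous convergence for \eqref{eq:SHE} is stated there as expected.

We treat both regimes for much larger classes of $F$ and $u_0$. Let $\mathfrak M$ be the set of nonzero measures $u_0\ge0$ on $\R^2$ for which there is $\alpha\in(0,1]$ such that, for every $a>0$,
\begin{equation}\label{eq:M}
u_0(B(y,\varrho))\le C_ae^{a|y|^2}\varrho^\alpha\qquad(y\in\R^2,\ 0<\varrho\le1).
\end{equation}
For $p\in\R$, let $\mathfrak F_p$ be the set of $F\in C^2((0,\infty))$ with
\[
|uF'(u)|+|u^2F''(u)|\le Cu^p .
\]

\begin{example}
The class $\mathfrak M$ contains $e^{h_0}$ for continuous $h_0$ with $h_0^+(y)=o(|y|^2)$, indicators of sets of positive measure, arc length on a line, and the natural measure on the middle-thirds Cantor set. We have $\log\in\mathfrak F_0$ and $u^p\in\mathfrak F_p$. If $F'$ and $F''$ grow polynomially at $0$ and $\infty$, then splitting $F'$ with a smooth cutoff gives $F\in\mathfrak F_p+\mathfrak F_q$ for some $p,q$.
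\end{example}

Let $u^{\rm flat}_\e$ be the solution with $u_0\equiv1$, and let $m_p=\E[u_\e^{\rm flat}(1,0)^p]$. Note that $m_0=m_1=1$. Given $u_0\in\mathfrak M$, $F\in\mathfrak F_p$, $t>0$ and a bounded measurable $f$ with compact support, set
\[
\mathcal X_\e=\frac1{g\,m_p}\int f(x)\big(F(u_\e(t,x))-\E F(u_\e(t,x))\big)\dd x,\qquad
I_\e(x)=\frac{\E[u_\e(t,x)F'(u_\e(t,x))]}{m_p\,\bar u(t,x)} .
\]
We denote the $1$-Wasserstein distance by $d_W$.

\begin{theorem}\label{th:main}
Assume \eqref{Q} and let $\kappa>0$. The following hold for all small $\e$.

\textup{(i)} The function $I_\e$ is locally bounded, uniformly in $\e$, and
\[
\E\Big|\mathcal X_\e-\frac1g\int f(x)I_\e(x)\big(u_\e(t,x)-\bar u(t,x)\big)\dd x\Big|\le Cg^{1-\kappa}.
\]
For $F=\log$ we have $I_\e=1/\bar u$. For $F(u)=u^p$ we have $I_\e=p\bar u^{p-1}+O(g^{1-\kappa})$ locally uniformly.

\textup{(ii)} Take $n$ sets of data $(\hb_\e^{(i)},u_0^{(i)},F_i,t_i,f_i)$ as above, with the same noise and with all $g^{(i)}$ of the same order $g$. Then
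\[
d_W\Big(\sum_{i=1}^n\mathcal X^{(i)}_\e,\ \mathcal N(0,\Sigma_\e^2)\Big)\le Cg^{1-\kappa},
\]
where, with $h_i=f_iI_\e^{(i)}$,
\begin{equation}\label{eq:Sigma}
\begin{gathered}
\Sigma_\e^2=\sum_{i,j}c_{ij}\int_0^{t_i\wedge t_j}\!\dd s\int\dd z\,
\bar u^{(i)}(s,z)\,\bar u^{(j)}(s,z)\,P_{t_i-s}h_i(z)\,P_{t_j-s}h_j(z),\\
c_{ij}=\frac{\sqrt{1-(\hb_\e^{(i)})^2}\sqrt{1-(\hb_\e^{(j)})^2}}{1-\hb_\e^{(i)}\hb_\e^{(j)}} .
\end{gathered}
\end{equation}
\end{theorem}

The Cram\'er--Wold device gives the following consequence.

\begin{cor}\label{cor:EW}
Assume \eqref{Q}. Jointly for finitely many $t>0$, $p\in\R$, $u_0\in\mathfrak M$ and test functions,
\[
\frac{\log u_\e-\E\log u_\e}{g}\Rightarrow\frac{\mathscr V}{\bar u},\qquad
\frac{u_\e^p-\E u_\e^p}{g\,m_p}\Rightarrow p\,\bar u^{p-1}\mathscr V .
\]
\end{cor}

\begin{rem}
Theorem \ref{th:main} contains Theorem \ref{th:NN}; see Remark \ref{rem:NN}. The divergence $\theta_\e\to\infty$ may be arbitrarily slow. For a general $F$ and $\hb_\e\to1$, we do not claim that $I_\e$ has a nonzero limit.
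\end{rem}

A Dirac mass is not in $\mathfrak M$. For that initial condition we study the height modulo constants.

\begin{theorem}[Narrow wedge]\label{th:wedge}
Assume \eqref{Q} and $u_0=\delta_0$. Let $f$ be bounded and compactly supported, with $\int f=0$. Then, for $t>0$,
\[
\frac1g\int f(x)\log\frac{u_\e(t,x)}{\rho_t(x)}\dd x\Rightarrow
\mathcal N\Big(0,\int_0^t\!\!\int\rho_s(z)^2\,\big(P_{t-s}(f/\rho_t)(z)\big)^2\dd z\,\dd s\Big).
\]
\end{theorem}

We turn to the critical window. Put $\chi_r=\phi_{\sqrt r}$ for $r>0$, $\chi_0=\delta_0$, and $u_{\e,r}(t)=\chi_r*u_\e(t)$. Define
\[
\cH^p_{\e,r}=\int f(x)\frac{u_{\e,r}(t,x)^p}{\E[u^{\rm flat}_{\e,r}(1,0)^p]}\dd x\quad(p\ne0),\qquad
\cH^0_{\e,r}=\int f(x)\big(\log u_{\e,r}(t,x)-\E\log u^{\rm flat}_{\e,r}(1,0)\big)\dd x .
\]
The renormalization constants do not depend on $t$, $x$ or $u_0$.

\begin{theorem}[Critical window]\label{th:crit}
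Assume \eqref{C}. Let $p\in\R$, $u_0\in\mathfrak M$, $t>0$ and $f\in C_c^\infty(\R^2)$.

\textup{(i)} For all small $r$ and all $\e^2\le r$,
\[
\E\big|\cH^p_{\e,0}-\cH^p_{\e,r}\big|\le C\,\frac{(\log\log r^{-1})^2}{\log r^{-1}} .
\]

\textup{(ii)} Let $\cH^p_{0,r}$, $r>0$, be the same functional of the SHF started from $u_0$. Then $\cH^p=\lim_{r\to0}\cH^p_{0,r}$ exists in $L^1$, and $\cH^p_{\e,0}\Rightarrow\cH^p$ jointly for finitely many $(p,u_0,t,f)$.

\textup{(iii)} As $\vartheta\to-\infty$, the variable $\sqrt{|\vartheta|/2\pi}\,(\cH^p-\E\cH^p)$ converges in law to $\lan f,p\bar u^{p-1}\mathscr V(t)\ran$ if $p\ne0$, and to $\lan f,\bar u^{-1}\mathscr V(t)\ran$ if $p=0$.
\end{theorem}

\begin{rem}
Let $p\neq0$ and $0\ne f\ge0$. By (iii), $\cH^p$ is not constant once $-\vartheta$ is large. Being nonnegative, it is then not Gaussian. So $\theta_\e\to\infty$ cannot be replaced by a fixed lower bound on $\theta_\e$ in Corollary \ref{cor:EW}. We do not prove that $\cH^p$ is nonconstant for every $\vartheta$. For $p=0$ and its class of data, \cite{BCC} proves finer results that we do not address, such as convergence in negative Sobolev spaces.
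\end{rem}

We work with the Feynman--Kac representation \cite{BC95}. Let $V_\e=\phi_\e*\phi_\e$. For a path $B$ and measures $\nu,\nu'$, define
\begin{gather*}
\Phi_{s,t}=\exp\Big(\beta_\e\int_s^t\!\!\int\phi_\e(B_{s'}-y)\,\xi(\dd s',\dd y)-\tfrac12\beta_\e^2V_\e(0)(t-s)\Big),\\
Z_{s,t}(\nu,\nu')=\iint\nu(\dd x)\nu'(\dd y)\,\rho_{t-s}(x-y)\,\DE_{s,x}^{t,y}[\Phi_{s,t}].
\end{gather*}
Here $\DE_{s,x}^{t,y}$ is the Brownian bridge expectation, and $\DE_\mu$ will refer to Brownian motion with initial law $\mu$. Then $u_\e(t,x)=Z_{0,t}(u_0,\delta_x)$. We write $\cF_{s,t}$ for the $\sigma$-field of the noise on $[s,t]$, and $\cF_t=\cF_{0,t}$.

\begin{rem}
The proof of Theorem \ref{th:NN} uses bounded moments of $u_\e(t,x)$, which are not available when $\hb_\e\to1$. We work instead with ratios of partition functions at successive dyadic times. The new steps are Proposition \ref{prop:reg}, which controls these ratios under every power tilt, the averaging bound of Proposition \ref{prop:avg}, and the convexity argument of Section \ref{sec:crit}.

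Several ideas come from earlier work.
\begin{itemize}
\item The separation of a local factor goes back to \cite{CSZ20,NN}. Geometric time scales are used at criticality in \cite{GT,BCC}.
\item Berger and Nakajima \cite{BN} propagate an energy bound for the polymer endpoint.
\item Liu and Xie \cite{LX} observed that Gaussian convexity \cite{E83,PV} controls negative moments at criticality. Lemma \ref{lem:neg} is a weak form of their inequality.
\item Critical moment bounds related to Lemma \ref{lem:mom}, some of them sharper, are in \cite{GQT,LZ,LX}. We prove the uniform version that we need by combining a product ansatz of Jastrow type \cite{J55} with Nash's argument \cite{N58}.
\item The use of independent time blocks in Subsection \ref{sub:clt} follows \cite{CCR}. For lattice models in dimension $d\ge3$, a comparison of SHE and KPZ fluctuations is in \cite{JN}.
\end{itemize}
\end{rem}

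\textbf{Note:} Constants $C,c>0$ may change from line to line and never depend on $\e$. For a random variable, $\|\cdot\|_q$ is the $L^q(\IP)$ norm. We often drop the subscript $\e$.

\textbf{Organization of the article.} Section \ref{sec:mom} contains moment bounds. Section \ref{sec:loc} separates the small scales from the solution. Theorems \ref{th:main} and \ref{th:wedge} are proved in Section \ref{sec:gauss}, and Theorem \ref{th:crit} in Section \ref{sec:crit}.

\section{Moment Estimates for Partition Functions}\label{sec:mom}

In this section $\e,\beta\in(0,1]$ are arbitrary subject to $\theta\ge-\Theta$, and $T\ge1$ is a fixed time horizon. Constants may depend on $\Theta$ and $T$. Put
\[
v=\beta^2V_\e,\qquad|z|_\e=(|z|^2+\e^2)^{1/2}.
\]
For $\e^2\le s\le1$, the scaling $(t,x)\mapsto(t/s,x/\sqrt s)$ preserves $\beta$ and acts by
\begin{equation}\label{eq:scale}
(\e,\theta)\mapsto\big(\e/\sqrt s,\ \theta+\tfrac12\log s^{-1}\big).
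\end{equation}
In the proofs of Lemmas \ref{lem:two} and \ref{lem:mom} we may therefore assume that $\theta$ exceeds any given constant. Indeed, otherwise $g\asymp1$ and we apply \eqref{eq:scale} with a fixed small $s$. If $\e^2>s$, then $v\le C$ and the claims are immediate.

\subsection{Two-particle estimates}

Let $K_t$ be the kernel of $e^{t(\Delta+v)}$ on $\R^2$. Set $k_t=K_t1$ and $\tau(t)=\int vk_t$.

\begin{lemma}\label{lem:two}
For $0<t\le T$,
\[
K_t(z,z')\le\frac{k_t(z)k_t(z')}{4\pi t},\qquad
\tau(T)=g^2+O(g^4),\qquad 0\le\tau'(t)\le \frac{Cg^4}{t}.
\]
\end{lemma}

\begin{proof}
The Duhamel series reads
\[
K_t=\sum_{n\ge0}\int_{t_0+\dots+t_n=t}P_{2t_0}vP_{2t_1}\cdots vP_{2t_n}.
\]
Multiply by $t=\sum_it_i$, and in the $i$th term use $t_i\rho_{2t_i}\le1/4\pi$. The factors to the left of $P_{2t_i}$ sum to at most $k_t(z)$, and those to the right to at most $k_t(z')$. This gives the first bound.

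For $m\in\{\frac12,1\}$ let $\mathsf G_m$ be the kernel of $(m-\Delta)^{-1}$. We have $2\pi\mathsf G_m*V_\e\le L+C$ everywhere, and $2\pi\mathsf G_m*V_\e\ge L-C$ on the support of $v$. The function $\psi_m=m\int_0^\infty e^{-mt}k_t\,\dd t$ is the Neumann series solving
\[
\psi_m=1+\mathsf G_m*(v\psi_m).
\]
Since $\beta^2=2\pi/(L+\theta)$, we get $\psi_m\le(L+\theta)/(\theta-C)$. Taking the infimum over the support of $v$ in the equation gives $\psi_m\ge(L+\theta)/(\theta+C)$ there. Hence
\begin{equation}\label{eq:vpsi}
v\psi_m=(g^2+O(g^4))V_\e .
\end{equation}
Regard $\tau$ as a distribution function, with an atom at $0$. Integrating \eqref{eq:vpsi} gives $\int e^{-mt}\tau(\dd t)=g^2+O(g^4)$ for both values of $m$. The second claim follows because $|1_{t\le T}-e^{-t}|\le C(e^{-t/2}-e^{-t})$. Finally, $\tau'(t)=\lan v,K_tv\ran\le\tau(t)^2/(4\pi t)$.
\end{proof}

\subsection{Positive and negative moments}

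For $n\ge2$ let $\mathsf H=\frac12\Delta+\sum_{i<j}v(x_i-x_j)$ on $\R^{2n}$, and let $\cK_t$ be the kernel of $e^{t\mathsf H}$. Integrating out the noise gives
\[
\E[Z_{0,t}(\nu,\nu')^n]=\lan\nu^{\otimes n},\cK_t\,\nu'^{\otimes n}\ran .
\]
Put $\ell(z)=1+g^2\log(1+|z|_\e^{-1})$ and $w(\mathbf x)=\max_{i<j}\ell(x_i-x_j)^{n^3}$.

\begin{lemma}\label{lem:mom}
We have $\cK_t1\le C_nw$ for $t\le T$, and $\cK_t(\mathbf x,\mathbf y)\le C_nw(\mathbf x)w(\mathbf y)$ for $1/T\le t\le T$.
\end{lemma}

\begin{proof}
(Step 1) We construct a smooth function $\Psi$ with
\begin{equation}\label{eq:super}
1\le\Psi\le Cw,\qquad\mathsf H\Psi\le C_0\Psi .
\end{equation}
For $d>0$ let
\[
\gamma(d)=\theta+\log(1+1/d),\qquad b(d)=-\frac{\gamma'(d)}{\gamma(d)}=\frac1{d(1+d)\gamma(d)} .
\]
The function $b$ is decreasing, $b(d)\le1/(\theta d)$, and $b(d/6)\le36\,b(d)$.

Let $\psi=\psi_1$. We have $1+\mathsf G_1*V_\e(z)\asymp1+\log(1+|z|_\e^{-1})$ and $|\nabla\mathsf G_1|*V_\e(z)\le C/(|z|_\e(1+|z|_\e))$. So \eqref{eq:vpsi} and the equation for $\psi$ give
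\begin{equation}\label{eq:psi}
\theta\psi(z)\asymp\gamma(|z|_\e),\qquad|\nabla\log\psi(z)|\le Cb(|z|_\e),\qquad(\Delta+v)\psi\le\psi .
\end{equation}
For a pair $S=\{i,j\}$ put $d_S=d_{ij}=|x_i-x_j|_\e$ and $\Psi_S=\psi(x_i-x_j)$. For a triple $S=\{i,j,k\}$ put
\[
d_S=d_{ij}+d_{jk}+d_{ik},\qquad\sigma_S=d_{ij}^{-1}+d_{jk}^{-1}+d_{ik}^{-1},\qquad\Psi_S=\gamma(d_S)/\theta .
\]
Let $\Psi$ be the product of the $\Psi_S$ over all pairs and triples. Then $1\le\Psi\le Cw$, and
\[
\frac{\mathsf H\Psi}{\Psi}\le\binom n2+\sum_{|S|=3}\frac{\Delta\Psi_S}{2\Psi_S}
+\frac12\sum_{S\ne S'}\nabla\log\Psi_S\cdot\nabla\log\Psi_{S'} .
\]

For a triple we have $\frac12\Delta d_S\ge\sigma_S\ge9/d_S$ and $|\nabla d_S|^2\le12$. Since $0\le\gamma''(d)\le d^{-2}$,
\[
\tfrac12\Delta\big(\gamma(d_S)\big)\le-\frac{\sigma_S}{d_S(1+d_S)}+\frac6{d_S^2}\le-\frac{\sigma_S}{6d_S(1+d_S)}+96 .
\]
The last inequality is checked separately for $d_S\le1/4$ and $d_S>1/4$. So each triple contributes at most $96-\frac16\sigma_Sb(d_S)$.

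A cross term vanishes unless $S$ and $S'$ intersect. Suppose they do, and that $d_S\le d_{S'}$. Choose a pair $\{i,j\}\subset S$ and a triple $S''$ with $\{i,j\}\subset S''\subset S\cup S'$. The triangle inequality gives $d_{S''}\le6d_{S'}$. The cross term is therefore at most
\[
Cb(d_S)b(d_{S'})\le\frac C{\theta d_{ij}}\,b(d_{S''})\le\frac C\theta\,\sigma_{S''}b(d_{S''}).
\]
For large $\theta$ the contributions of the triples absorb all cross terms. This proves \eqref{eq:super}.

For fixed $\e$, the function $\Psi$ and its first two derivatives are bounded. It\^o's formula thus gives $\cK_t\Psi\le e^{C_0t}\Psi$, and the first claim follows.

(Step 2) Take $0\le\varphi_0\in C_c^\infty(\R^{2n})$ with $\int\varphi_0\Psi=1$. Let
\[
\varphi_t=e^{-(C_0+1)t}\cK_t\varphi_0,\qquad\zeta=\varphi_t/\Psi,\qquad y(t)=\int\varphi_t^2 .
\]
By symmetry of $\cK_t$ we have $\int\zeta\Psi^2\le1$. Integration by parts gives
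\[
\int\varphi_t\mathsf H\varphi_t=\int\varphi_t^2\,\frac{\mathsf H\Psi}\Psi-\frac12\int\Psi^2|\nabla\zeta|^2,
\]
so $y'\le-\|\zeta\|_{H^1}^2$.

Fix $2<q<2n/(n-1)$. Every power of $\Psi$ has bounded integral over unit cubes, uniformly in the cube and in $\e$. The H\"older and Sobolev inequalities on each cube give $\int\zeta^q\Psi^2\le C\|\zeta\|_{H^1}^q$. By H\"older's inequality again,
\[
y^{q-1}\le\Big(\int\zeta\Psi^2\Big)^{q-2}\int\zeta^q\Psi^2\le C\|\zeta\|_{H^1}^q .
\]
Hence $y'\le-cy^{2-2/q}$, and so $y(t)\le Ct^{-q/(q-2)}$. For two such functions $\varphi_0,\tilde\varphi_0$ and $1/T\le t\le T$ we get
\[
\lan\varphi_0,\cK_t\tilde\varphi_0\ran=\lan\cK_{t/2}\varphi_0,\cK_{t/2}\tilde\varphi_0\ran\le C .
\]
Letting them concentrate at $\mathbf x$ and $\mathbf y$ proves the second claim.
\end{proof}

\begin{lemma}[cf.\ \cite{LX}]\label{lem:neg}
Let $X=\int\exp(\xi(h)-\frac12\|h\|^2)\,\pi(\dd h)$, where $\pi$ is a probability measure on $L^2(\R\times\R^2)$. For $q>0$ there is $C=C(q)$ such that $\E X^{-q}\le C(\E X^2)^C$.
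\end{lemma}

\begin{proof}
By martingale convergence and Fatou's lemma, it suffices to treat the conditional expectation of $X$ given finitely many Gaussian coordinates. Then $\log X$ is a convex function of a standard Gaussian vector. Let $\mathsf F$ be the standard normal distribution function. Ehrhard's inequality \cite{E83} says that $\mathsf F^{-1}$ of the Gaussian measure is concave under Minkowski combinations of convex sets. So $\mathsf h(y)=\mathsf F^{-1}(\IP(\log X\le y))$ is concave.

Let $A^2=2\log(4\E X^2)$. The Paley--Zygmund inequality gives $\IP(X>\frac12)\ge e^{-A^2/2}$, so $\mathsf h(-\log2)\le A$. Markov's inequality gives $\mathsf h(y_1)\ge2A$ for $y_1=-\log(1-\mathsf F(2A))\le CA^2$. By concavity,
\[
\IP(\log X\le-\log2-y)\le\mathsf F(A-cy/A)\qquad(y>0).
\]
Integrating this bound yields $\E X^{-q}\le Ce^{CA^2}$.
\end{proof}

We measure the regularity of a probability measure $\mu$ at scale $\sqrt s$ by
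\[
\sN_s(\mu)=\iint\Big(1+\frac{\sqrt s}{|x-y|}\Big)\mu(\dd x)\mu(\dd y),\qquad
\sL_s(\mu)=1+\log\iint\Big(1+\frac{\sqrt s}{|x-y|_\e}\Big)\mu(\dd x)\mu(\dd y).
\]
Clearly $\sL_s\le1+\log\sN_s$. For $Y\ge1$ with mean $m$ we have $\log Y\le\log m+\log_+(Y/m)$, and the last term has bounded moments. Therefore
\begin{equation}\label{eq:wL}
\lan\mu^{\otimes n},w\ran\le C\sL_1(\mu)^C .
\end{equation}

\begin{lemma}\label{lem:step}
Let $\e^2\le s\le1$ and $s/2\le s'\le s$. Let $A$ be an event for the path on $[0,s']$ with $\DE_\mu[1_A]\ge1/2$. Put $Y=\DE_\mu[\Phi_{0,s'};A]$ and $\mu'=Y^{-1}\DE_\mu[\Phi_{0,s'};A,\,B_{s'}\in\cdot\,]$. For every $q\in\R$ there is $C$ such that
\[
\E\big[Y^q\,\sN_s(\mu')^{1/2}\big]\le C\sL_s(\mu)^C .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:scale} we may take $s=1$. Lemmas \ref{lem:mom} and \ref{lem:neg} together with \eqref{eq:wL} bound every real moment of $Y$ by $C\sL_1(\mu)^C$. Dropping $A$, we have
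\[
\E[Y^2\sN_1(\mu')]\le\iint\mu(\dd x)\mu(\dd y)\int K_{s'}(x-y,z)\big(1+|z|^{-1}\big)\dd z .
\]
By Lemma \ref{lem:two}, the inner integral is at most $k_{s'}(x-y)\big(2+C\int_{|z|\le1}k_{s'}(z)|z|^{-1}\dd z\big)$. Lemma \ref{lem:mom} with $n=2$ gives $k_{s'}\le C\ell^8$. Hence $\E[Y^2\sN_1(\mu')]\le C\sL_1(\mu)^C$, and the Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\subsection{Dependence on the initial condition and the test function}

Expand the two-particle semigroup at the first and last interaction times, $s$ and $s+l$, and separate the center of mass from the relative position. This gives
\begin{equation}\label{eq:cov}
\begin{split}
&\Cov\big(Z_{0,t}(\nu_1,\nu_1'),Z_{0,t}(\nu_2,\nu_2')\big)\\
&\qquad=\int_0^t\dd s\int_{l\le t-s}\mathsf T(\dd l,\dd z,\dd z')\,
\big\lan\Pi_s^z(\nu_1,\nu_2),P_{l/2}\Pi_{t-s-l}^{z'}(\nu_1',\nu_2')\big\ran,
\end{split}
\end{equation}
where
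\begin{gather*}
\Pi_s^z(\nu_1,\nu_2)=P_s\nu_1(\cdot+z/2)\,P_s\nu_2(\cdot-z/2),\\
\mathsf T=\delta_0(\dd l)\,v(z)\dd z\,\delta_z(\dd z')+v(z)K_l(z,z')v(z')\,\dd l\,\dd z\,\dd z'.
\end{gather*}
The $l$-marginal of $\mathsf T$ is $\tau(\dd l)$. If both variables are conditioned on the noise in a time interval, the integral is restricted to those $[s,s+l]$ inside that interval. For two noise strengths $\beta_1,\beta_2$, the same formula holds with $\beta^2=\beta_1\beta_2$.

For a finite signed measure $\nu$ let $\cE_\sigma(\nu)=\int_0^\sigma\|P_s\nu\|_{L^2}^2\,\dd s$.

\begin{lemma}\label{lem:L2}
Let $2/T\le t\le T$ and $\sigma\le t/2$. Then
\[
\Var Z_{0,t}(\nu,\nu')\le Cg^2\cE_T(\nu)\cE_T(\nu'),\qquad\|Z_{0,t}(\nu,\nu')\|_2^2\le C\cE_T(\nu)\cE_T(\nu'),
\]
\[
\|Z_{0,t}(\nu,\nu')-Z_{\sigma,t}(\nu,\nu')\|_2^2\le C\cE_\sigma(\nu)\cE_T(\nu').
\]
By time reversal, the same bound holds for $Z_{0,t}-Z_{0,t-\sigma}$ with $\cE_T(\nu)\cE_\sigma(\nu')$ on the right.
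\end{lemma}

\begin{proof}
Let first $\sigma\le t$. We have $\E[Z_{0,t}(\nu,\nu')\mid\cF_{\sigma,t}]=Z_{\sigma,t}(P_\sigma\nu,\nu')$. So the squared $L^2$ distance between this variable and $Z_{0,t}(\nu,\nu')$ is the part of \eqref{eq:cov} with $s\le\sigma$. One of $s$, $l$ and $s'=t-s-l$ is at least $t/3$.
\begin{itemize}
\item If $s'\ge t/3$, then $\|P_{s'}\nu'\|_\infty^2\le C\|P_{t/6}\nu'\|_{L^2}^2\le C\cE_T(\nu')$. The inner product is then at most $C\|P_s\nu\|_{L^2}^2\cE_T(\nu')$ in absolute value.
\item If $s\ge t/3$, it is likewise at most $C\cE_\sigma(\nu)\|P_{s'}\nu'\|_{L^2}^2$.
\item If $l\ge t/3$, it is at most $C\|P_s\nu\|_{L^2}^2\|P_{s'}\nu'\|_{L^2}^2$, and $\tau'(l)\le Cg^4$.
\end{itemize}
By Lemma \ref{lem:two} the total is at most $Cg^2\cE_\sigma(\nu)\cE_T(\nu')$. The case $\sigma=t$ gives the variance bound. The second bound follows because the mean is $\lan P_{t/2}\nu,P_{t/2}\nu'\ran$.

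For the third, apply the second to $Z_{\sigma,t}(\nu-P_\sigma\nu,\nu')$. Plancherel's identity and $(1-e^{-x})^2\le1-e^{-2x}$ give $\cE_T(\nu-P_\sigma\nu)\le\cE_\sigma(\nu)$.
\end{proof}

For Theorem \ref{th:wedge} we must let $u_0$ depend on $\e$. Put $\varrho_0=g^4$ under \eqref{Q} and $\varrho_0=1$ under \eqref{C}, and let $\Gamma=\log(e/\varrho_0)$. Call $u_0$ \emph{admissible} if some fixed ball has $u_0$-mass bounded below, and \eqref{eq:M} holds with $1\wedge(\varrho/\varrho_0)^\alpha$ in place of $\varrho^\alpha$. Every fixed $u_0\in\mathfrak M$ is admissible for small $\e$.

From now on $u_0$ is admissible. All bounds depend on $u_0$ only through the constants in this definition, and are locally uniform in $t>0$.

\begin{lemma}\label{lem:data}
Let $\mu$ be a probability measure and $\nu$ a signed measure of total variation at most $C$, both supported in a fixed ball. Let $\sigma\le t/2$, $q\in\R$ and $\kappa>0$.
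\begin{enumerate}
\item[(a)] $\E[Z_{0,t}(\mu,u_0)^q]\le C(\Gamma\sL_1(\mu))^C$.
\item[(b)] $\Var Z_{0,t}(\mu,u_0)\le Cg^{2-\kappa}\,\Gamma^C(1+\log\sN_1(\mu))^C$.
\item[(c)] $\|Z_{0,t}(\nu,u_0)\|_1\le C\Gamma\cE_T(\nu)^{1/4}$ and $\|Z_{0,t}(\nu,u_0)-Z_{\sigma,t}(\nu,u_0)\|_1\le C\Gamma\cE_\sigma(\nu)^{1/4}$.
\item[(d)] Under \eqref{C}, $\|Z_{0,t}(\nu,u_0)-Z_{0,t-\sigma}(\nu,u_0)\|_1\le C\sigma^{\alpha/8}\cE_T(\nu)^{1/4}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $k\in\mathbb Z^2$ let $u_0^k$ be the restriction of $u_0$ to $k+[0,1)^2$. For every $a>0$, admissibility gives $u_0^k(\R^2)\le Ce^{a|k|^2}$ and $\lan(u_0^k)^{\otimes n},w\ran\le C\Gamma^Ce^{a|k|^2}$. Covering the square by balls of radius $\sqrt s$ also gives, for $s\le T$,
\begin{equation}\label{eq:es}
\|P_su_0^k\|_\infty+\|P_su_0^k\|_{L^2}^2\le Ce^{a|k|^2}\mathsf e(s),\qquad
\mathsf e(s)=s^{-1}\big(1\wedge\sqrt s/\varrho_0\big)^\alpha .
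\end{equation}
Note that $\int_0^T\mathsf e\le C\Gamma$. On the other hand, with $c$ independent of $a$,
\begin{equation}\label{eq:decay}
\|Z_{0,t}(\nu,u_0^k)\|_1\le\lan|\nu|,P_tu_0^k\ran\le Ce^{-c|k|^2}.
\end{equation}
Lemma \ref{lem:mom} bounds $\|Z_{0,t}(\mu,u_0^k)\|_{2n}$ by $C(\Gamma\sL_1(\mu))^Ce^{a|k|^2}$. Interpolating with \eqref{eq:decay} and taking $a$ small, we get
\begin{equation}\label{eq:decayn}
\|Z_{0,t}(\mu,u_0^k)\|_n\le C(\Gamma\sL_1(\mu))^Ce^{-c|k|^2}.
\end{equation}
Summing over $k$ proves (a) for $q\ge0$. The mean $\lan\mu,\bar u(t)\ran$ is bounded below, so Lemma \ref{lem:neg} gives the case $q<0$.

For (b), the standard deviation of the $k$th term is bounded both by Lemma \ref{lem:L2} and by \eqref{eq:decayn}. Take the geometric mean of the two bounds with weights $1-\kappa/2$ and $\kappa/2$, choose $a$ small, and sum. Here we use $\cE_T(\mu)\le C(1+\log\sN_1(\mu))$.

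For (c) and (d), argue in the same way with Lemma \ref{lem:L2} and \eqref{eq:decay}, with equal weights.
\end{proof}

\section{Localized Partition Functions}\label{sec:loc}

Assume \eqref{Q} or \eqref{C}, and fix $p\in\R$ and $t>0$. We reverse the noise in time on $[0,t]$, so that $\lan\nu,u(t-s)\ran=Z_{s,t}(\nu,u_0)$. The point $x$ ranges over a fixed ball.

Let $\delta$ be small, with $r\vee\e^2\le\delta\le\varrho_0$ and $r\ge0$. Put $\lambda=\log\delta^{-1}$, and write $X\lesssim X'$ for $X\le C\lambda^CX'$. Choose $J\ge0$ with $r\vee\e^2\le2^{-J}\delta<2(r\vee\e^2)$. Set $s_{-1}=0$ and, for $0\le j\le J$,
\[
s_j=2^{j-J}\delta,\qquad\lambda_j=\log s_j^{-1},\qquad
A_j=\Big\{\sup_{s_{j-1}\le s\le s_j}|B_s-B_{s_{j-1}}|\le\sqrt{s_j}\,\lambda_j\Big\}.
\]
The event $A_j^c$ has probability at most $Ce^{-c\lambda_j^2}$, so $\bigcap_jA_j$ has probability at least $1/2$. With $\mu_{-1}(x)=\chi_r(\cdot-x)$, define
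\[
Y_j(x)=\DE_{\mu_{-1}(x)}[\Phi_{0,s_j};A_0\cap\dots\cap A_j],
\]
and let $\mu_j(x)$ be the law of $B_{s_j}$ under the corresponding normalized path measure. Put
\[
N_j=\sN_{s_j}(\mu_j),\qquad\Lambda_j=1+\log N_j,\qquad M_j=\E Y_j^p,
\]
with $Y_{-1}=N_{-1}=\Lambda_{-1}=M_{-1}=1$ and $\lambda_{-1}=\lambda_0$. The numbers $M_j$ do not depend on $x$, $t$ or $u_0$.

There is a radius $\sR_j=C\sqrt{s_j}\lambda_j$ such that $\mu_j(x)$ is supported in $B(x,\sR_j)$, and $(Y_i(x),\mu_i(x))_{i\le j}$ depends only on the noise in $[0,s_j]\times B(x,\sR_j)$. We drop the index when $j=J$.

\subsection{Regularity of the endpoint under a tilt}

The event $A_j$ depends only on increments. So the Markov property and Lemma \ref{lem:step} give, for $-1\le i<j\le J$ and $q\in\R$,
\begin{equation}\label{eq:step}
\E\big[(Y_j/Y_i)^qN_j^{1/2}\,\big|\,\cF_{s_i}\big]\le C\sL_{s_j}(\mu_i)^C\le C\big((j-i)\Lambda_i\big)^C .
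\end{equation}
For $i=-1$ we used $\sL_{s_0}(\chi_r)\le C$. Note also that $j-i\le C\lambda_i$.

\begin{proposition}\label{prop:reg}
Uniformly in $-1\le i\le j\le J$,
\[
\E[Y_j^pN_j^{1/2}]\le CM_j,\qquad M_j/M_i+M_i/M_j\le C\lambda_i^C .
\]
The same holds if the restrictions $A_j$ are omitted.
\end{proposition}

\begin{proof}
Let $n_j=\E[Y_j^pN_j^{1/2}]/M_j$. For consecutive indices $j,j+1$, the right side of \eqref{eq:step} is at most $CN_j^{1/8}$. Jensen's inequality under the law $M_j^{-1}Y_j^p\,\IP$ then gives
\[
\E[Y_{j+1}^pN_{j+1}^{1/2}]\le C\E[Y_j^pN_j^{1/8}]\le CM_jn_j^{1/4}.
\]
Next use \eqref{eq:step} with $q=-p$ and the inequality $\E[X|\cF]\ge1/\E[X^{-1}|\cF]$. By Jensen's inequality again,
\[
M_{j+1}\ge c\,\E[Y_j^pN_j^{-1/8}]\ge cM_jn_j^{-1/4}.
\]
Thus $n_{j+1}\le Cn_j^{1/2}$. Since $n_{-1}=1$, the sequence is bounded. The same two estimates from $i$ to $j$ now give the second claim. The argument is unchanged without the restrictions.
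\end{proof}

\subsection{Factorization of the solution}

Let $U=u(t-\delta)$, which is independent of $\cF_\delta$. Put $S(x)=\lan\mu(x),U\ran$, and let $\Q=\Q_x$ be the law $M^{-1}Y(x)^p\,\IP$. Lemma \ref{lem:data}(a) gives
\begin{equation}\label{eq:S}
\E[S^q\mid\cF_\delta]\lesssim\Lambda^C\qquad(q\in\R).
\end{equation}

\begin{proposition}\label{prop:fact}
We have $u_{\e,r}(t,x)=Y(x)\big(S(x)+\Xi(x)\big)$, where $\Xi\ge0$ and $\E_\Q\,\Xi^n\le C_n\delta^n$ for every $n\ge1$.
\end{proposition}

\begin{proof}
Split the paths according to the first $j$ for which $A_j$ fails. This gives $\Xi=\sum_{j=0}^J\Xi_jY_{j-1}/Y$, where $\Xi_j$ is the contribution of $A_j^c$ to $Z_{s_{j-1},t}(\mu_{j-1},u_0)$.

Condition on $\cF_{s_{j-1}}$. By Lemma \ref{lem:data}(a), each positive moment of $\Xi_j$ is at most $C(\lambda_j\Lambda_{j-1})^C$. Its mean is the Brownian expectation of $1_{A_j^c}\bar u(t-s_j,B_{s_j})$, which is at most $Ce^{-c\lambda_j^2}$ by the Cauchy--Schwarz inequality. By interpolation, each positive moment is at most $C\Lambda_{j-1}^Ce^{-c\lambda_j^2}$. Hence \eqref{eq:step} and Proposition \ref{prop:reg} give
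\[
\E\big[Y^p(\Xi_jY_{j-1}/Y)^n\big]=\E\big[Y_{j-1}^p(Y/Y_{j-1})^{p-n}\Xi_j^n\big]
\le Ce^{-c\lambda_j^2}\,\E[Y_{j-1}^p\Lambda_{j-1}^C]\le CMe^{-c\lambda_j^2}.
\]
Sum over $j$ by Minkowski's inequality.
\end{proof}

\subsection{Spatial averaging}

Write $\omega(y)=y+y^{-1}$.

\begin{proposition}\label{prop:avg}
Let $0\le j\le J$. Let $D(x)$ be a measurable function of $x$, $U$ and $(Y_{j-1},Y_j,\mu_j)(x)$. Suppose that for a fixed $n$,
\[
\E[D(x)^2\mid\cF_\delta]^{1/2}\le\big(Y_j^p\,\Lambda_j^n\,\omega(Y_j/Y_{j-1})^n\big)(x).
\]
Then, for bounded $f$ with compact support,
\[
\Big\|\int f(x)\big(D(x)-\E[D(x)\mid U]\big)\dd x\Big\|_2\le C\sqrt{s_j}\,\lambda_j^CM .
\]
\end{proposition}

\begin{proof}
For $i<j$ put $D_i(x)=\E[D(x)^2|\cF_{s_i}]^{1/2}$. By \eqref{eq:step} and H\"older's inequality, $D_i\le CY_i^p(\lambda_i\Lambda_i)^C$. By Proposition \ref{prop:reg}, this upper bound has mean at most $C\lambda_i^CM$.

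If $|x-y|>2\sR_j$, then $D(x)$ and $D(y)$ are independent given $U$. Otherwise let $i\geq0$ be the largest index with $2\sR_i<|x-y|$, or $i=-1$ if there is none. Then $i<j$ and $|x-y|\le2\sR_{i+1}$, so $\lambda_i\le C\log|x-y|^{-1}$. The pairs $(Y_i,\Lambda_i)$ at $x$ and at $y$ are independent. Therefore
\[
\E|D(x)D(y)|\le\E[D_i(x)D_i(y)]\le CM^2\big(\log|x-y|^{-1}\big)^C .
\]
Since $U$ is independent of $\cF_\delta$, Minkowski's inequality also gives $\|\E[D(x)|U]\|_2\le\E D_{j-1}(x)\le C\lambda_j^CM$. Integrating the conditional covariance over $|x-y|\le2\sR_j$ proves the claim.
\end{proof}

\begin{cor}\label{cor:local}
If $G$ is measurable and $|\partial_hG(x,h)|\le Ce^{ph}$, then $\Var\int f(x)G(x,\log Y(x))\dd x\lesssim\delta M^2$.
\end{cor}

\begin{proof}
The increment $G(x,\log Y_j)-G(x,\log Y_{j-1})$ is at most $CY_j^p\omega(Y_j/Y_{j-1})^{|p|+1}$ in absolute value. Apply Proposition \ref{prop:avg} to each increment and sum over $j$.
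\end{proof}

\section{Proofs of Theorems \ref{th:main} and \ref{th:wedge}}\label{sec:gauss}

Assume \eqref{Q}. Then $g^2\ge c/L$, so $\e$ is smaller than every power of $g$. We write $X\prec X'$, or $X=O_\prec(X')$, if $|X|\le C_\kappa g^{-\kappa}X'$ for every $\kappa>0$.

The idea is that $u=\bar u\,YW$, with $W$ close to $1$ under every tilt. The factor $Y$ fluctuates strongly, but it averages out in space. A Taylor expansion in $W$ thus reduces the problem to the following linear statement. Applied with $h_i=f_iI_\e^{(i)}$, it yields part (ii) of Theorem \ref{th:main} from part (i).

\begin{proposition}\label{prop:clt}
In the setting of Theorem \ref{th:main}(ii), let $h_1,\dots,h_n$ be uniformly bounded functions supported in a fixed ball, possibly depending on $\e$. Put $X^i=\lan h_i,u^{(i)}(t_i)-\bar u^{(i)}(t_i)\ran$. Then
\[
d_W\Big(\sum_iX^i/g^{(i)},\ \mathcal N(0,\Sigma_\e^2)\Big)\prec g .
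\]
\end{proposition}

\subsection{Proof of Theorem \ref{th:main}(i)}\label{sub:lin}

Apply Section \ref{sec:loc} with $r=0$ and $\delta=g^8$, so that $\lambda\prec1$ and $\sR\prec g^4$. Write $\bar u=\bar u(t,x)$, $\bar U=\bar u(t-\delta)$ and $W=(S+\Xi)/\bar u$. Then $u(t,x)=\bar u\,YW$.

(Step 1) Since $\bar u$ is smooth at positive times,
\begin{equation}\label{eq:W}
W-1=\bar u^{-1}\lan\mu,U-\bar U\ran+O(\Xi+\sR).
\end{equation}
Under $\Q$, the variable $\Lambda$ has bounded moments by Proposition \ref{prop:reg}, and the conditional law of $U$ given $\cF_\delta$ is unchanged. So \eqref{eq:S}, Lemma \ref{lem:data}(b) and Proposition \ref{prop:fact} give $\E_\Q\,\omega(W)^n\prec1$ and $\E_\Q(W-1)^2\prec g^2$. By H\"older's inequality,
\begin{equation}\label{eq:Wmom}
\E_\Q\big[|W-1|^k\omega(W)^n\big]\prec g^k\qquad(k=1,2,\ n\ge0).
\end{equation}
In particular $\E[u(t,x)^p]=M\bar u^p(1+O_\prec(g))$. The case $u_0\equiv1$, $t=1$ gives $m_p=M(1+O_\prec(g))$. The claims about $I_\e$ follow.

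(Step 2) Let $G(h)=F(e^h)$, so that $|G'|+|G''|\le Ce^{ph}$. Put $H(x)=\log\bar u+\log Y(x)$. Taylor's formula gives
\[
|F(u(t,x))-G(H)-G'(H)(W-1)|\le CY^p(W-1)^2\omega(W)^C .
\]
The right side has mean $O_\prec(g^2M)$ by \eqref{eq:Wmom}. By Corollary \ref{cor:local}, $\int fG(H)$ is within $O_\prec(g^4M)$ of its mean in $L^2$. Using \eqref{eq:W}, we conclude that $\int fF(u)$ equals
\[
\int f(x)D(x)\dd x,\qquad D(x)=\bar u^{-1}G'(H(x))\,\lan\mu(x),U-\bar U\ran,
\]
up to a deterministic constant and an $L^1$ error $O_\prec(g^2M)$.

(Step 3) By \eqref{eq:S} and Proposition \ref{prop:avg} with $j=J$, we may replace $D(x)$ by
\[
\E[D(x)\mid U]=\bar u^{-1}\lan q^x,U-\bar U\ran,\qquad q^x=\E[G'(H(x))\mu(x)],
\]
at a cost $O_\prec(g^4M)$. By translation invariance, $|q^x|\le CM\,q(\cdot-x)$, where $q=\E_{\Q_0}[\mu(0)]$ is a probability measure on $B(0,\sR)$. Define
\[
h(x)=\frac{f(x)\,\E G'(H(x))}{M\bar u(t,x)},\qquad
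\nu=\frac1M\int\frac{f(x)}{\bar u(t,x)}\,q^x\,\dd x-h .
\]
The function $h$ is bounded, and $|P_s\nu|\le C\int q(\dd z)\,|f|*|\rho_s(\cdot-z)-\rho_s|$. Hence $\|P_s\nu\|_{L^2}\le C(1\wedge\sR/\sqrt s)$, and $\cE_T(\nu)\prec\delta$. Also $\cE_\delta(h)\le C\delta$. Since $\delta^{1/4}=g^2$, Lemma \ref{lem:data}(c) gives
\[
\|\lan\nu,U\ran\|_1+\|\lan h,U\ran-\lan h,u(t)\ran\|_1\prec g^2 .
\]
So $\int fF(u)$ equals $M\lan h,u(t)\ran$ up to a constant and an $L^1$ error $O_\prec(g^2M)$. Centering both variables at most doubles this error.

(Step 4) We have $|G'(H+\log W)-G'(H)|\le CY^p|W-1|\omega(W)^C$. So \eqref{eq:Wmom} gives $\|Mh-m_pfI_\e\|_\infty\prec gM$.

A function $h'$ supported in a fixed ball is a combination of two probability densities bounded by $C$, with coefficients $O(\|h'\|_\infty)$. Lemma \ref{lem:data}(b) therefore gives $\|\lan h',u(t)-\bar u(t)\ran\|_2\prec g\|h'\|_\infty$. Replacing $Mh$ by $m_pfI_\e$ thus costs $O_\prec(g^2M)$. Dividing by $gm_p$ completes the proof.\qed

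\begin{rem}\label{rem:NN}
Let $\hb<1$ be fixed. Then $\ell\le C$, so $m_q\asymp1$ for all $q$ by Lemmas \ref{lem:mom} and \ref{lem:neg}. By Step 1, all real moments of $u(t,x)$ are bounded. Step 1 with $p=0$ also shows that $u(t,x)/\bar u(t,x)$ has the same limit law as in the flat case, namely that of $e^{X_{\hb}}$. Hence $m_pI_\e\to\E[F'(e^{X_{\hb}}\bar u)e^{X_{\hb}}]$. The functions in Theorem \ref{th:NN} lie in $\mathfrak F_0+\mathfrak F_2$, so that theorem follows.
\end{rem}

\subsection{Proof of Proposition \ref{prop:clt}}\label{sub:clt}

Here time runs forward. We omit the index $i$ when only one solution is involved.

(Step 1) Discard the pieces $u_0^k$ with $|k|^2>C_1\log g^{-1}$. For large $C_1$, this changes $X$ by $O(g^3)$ in $L^1$, by \eqref{eq:decay}. It also changes $\Sigma_\e$ by $O(g^3)$. Indeed, $\Sigma_\e$ is a seminorm of the functions $\bar u^{(i)}(s)P_{t_i-s}h_i$, bounded by the sum of their $L^2(\dd s\,\dd z)$ norms. Moreover,
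\[
\int_0^t\!\!\int(P_su_0^k)^2(P_{t-s}h)^2\le C\Gamma e^{-c|k|^2},
\]
because $|P_{t-s}h(z)|\le Ce^{-c|z|^2}$ and $\rho_s(z-y)\rho_s(z-y')=\rho_{2s}(y-y')\rho_{s/2}(z-\frac{y+y'}2)$.

Since $a$ is arbitrary in \eqref{eq:es}, we may now assume
\[
u_0(\R^2)\prec1,\qquad\|\bar u(s)\|_\infty+\|\bar u(s)\|_{L^2}^2\prec\mathsf e(s).
\]

(Step 2) Put $\sigma=g^{8+16/\alpha}$ and $\eta=\sigma^{10}$, so that $\int_0^{2\sigma}\mathsf e\le Cg^8$. For integers $k$ with $\sigma\le k\eta\le T$, let $X_k=\E[X\mid\cF_{k\eta,(k+1)\eta}]$. These variables are centered and independent.

Let $d(s)$ be the distance from $s$ to the next multiple of $\eta$. For small $\kappa$ we have $\mathsf e(s)\le\varrho_0^{-2\kappa}s^{\kappa-1}$. Also, each $L^q[0,T]$ norm of $\log(eT/d)$, $q<\infty$, is $O(\log\eta^{-1})$. H\"older's inequality gives
\begin{equation}\label{eq:elog}
\int_0^T\mathsf e(s)\log\frac{eT}{d(s)}\,\dd s\prec1 .
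\end{equation}
The quantity $\Var(X-\sum_kX_k)=\Var X-\sum_k\Var X_k$ is the part of \eqref{eq:cov} where $[s,s+l]$ lies in none of the blocks. By Lemma \ref{lem:two} and \eqref{eq:elog}, it is at most
\[
C\int_0^t\|\bar u(s)\|_{L^2}^2\big(\tau(T)1_{s\le2\sigma}+\tau(T)-\tau(d(s))\big)\dd s\prec g^4 .
\]
So we may replace $\sum_iX^i/g^{(i)}$ by $\sum_k\zeta_k$, where $\zeta_k=\sum_iX_k^i/g^{(i)}$.

(Step 3) We compute $\sum_k\Cov(X_k^i,X_k^j)$ from \eqref{eq:cov}, with $t=t_i\wedge t_j$ and terminal functions $P_{t_i-t}h_i$, $P_{t_j-t}h_j$. The value of $g^2$ belonging to $\beta^2=\beta^{(i)}\beta^{(j)}$ is $c_{ij}g^{(i)}g^{(j)}$.

The times $s\notin[2\sigma,t-\sigma]$ contribute $O_\prec(g^{10})$. For the other times we have $l\le d(s)\le\eta$ and $|z|,|z'|\le C\e$. By the gradient bound for the heat semigroup, setting $l=0$ and $z=z'=0$ changes the inner product by $O_\prec(\sqrt\eta\,\sigma^{-3/2})$. By Lemma \ref{lem:two}, the remaining mass of $\mathsf T$ is
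\[
\tau(d(s))=c_{ij}g^{(i)}g^{(j)}+O\big(g^4\log(eT/d(s))\big).
\]
With \eqref{eq:elog}, we find that $\mathsf s^2=\sum_k\Var\zeta_k$ satisfies $|\mathsf s^2-\Sigma_\e^2|\prec g^2$. Thus $|\mathsf s-\Sigma_\e|\prec g$.

(Step 4) We can write
\[
X_k=\int\bar u(k\eta,x)\big(\mathcal Y(x)-\E\mathcal Y(x)\big)\dd x,
\]
where $\mathcal Y(x)$ is a partition function from $x$, of duration at most $\eta$, with a bounded terminal function. Note that $\|\bar u(k\eta)\|_{L^1}+\|\bar u(k\eta)\|_\infty\prec\sigma^{-1}$.

Restrict the paths to stay within $\varrho=\sqrt\eta\log\eta^{-1}$ of $x$. The resulting change in $X_k$ is $O_\prec(\sigma^{-1}e^{-c\log^2\eta})$ in $L^1$, and $O_\prec(\sigma^{-1})$ in $L^8$ by Lemma \ref{lem:mom}. So it is $O(\eta)$ in $L^4$.

After the restriction, $\E\prod_{m=1}^4(\mathcal Y(x_m)-\E\mathcal Y(x_m))$ vanishes unless each point is within $3\varrho$ of another. In that case the points split into two pairs of diameter at most $6\varrho$, and Lemma \ref{lem:mom} bounds the expectation by $Cw(\mathbf x)$. Integrating gives $\E X_k^4\prec\eta^2\sigma^{-4}$. Hence
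\[
\sum_k\E|\zeta_k|^3\prec g^{-3}\eta^{1/2}\sigma^{-3}=g^{-3}\sigma^2\le g^3 .
\]
The Berry--Esseen bound in Wasserstein distance for independent centered summands \cite[Chapter 3]{CGS} reads
\[
d_W\Big(\sum_k\zeta_k,\ \mathcal N(0,\mathsf s^2)\Big)\le C\mathsf s^{-2}\sum_k\E|\zeta_k|^3 .
\]
If $\mathsf s\ge g$, this is $O_\prec(g)$. If $\mathsf s<g$, the distance is at most $2\mathsf s<2g$. Together with Step 3, this proves the proposition.\qed

\subsection{Proof of Theorem \ref{th:wedge}}

Let $\delta=g^4$ and $\sR=C\sqrt\delta\log\delta^{-1}$. Let $\mu$ be $u(\delta)$ normalized to have mass one. This is the endpoint law of the unrestricted polymer from the origin, so Proposition \ref{prop:reg} with $p=0$ gives $\E\sN_\delta(\mu)^{1/2}\le C$.

Apply Proposition \ref{prop:fact} to this polymer, with $p=0$ and flat terminal condition. The unrestricted partition function at time $\delta$ equals $Y(1+\E[\Xi|\cF_\delta])$. Hence $\E\mu(B(0,\sR)^c)\le C\delta$. With probability tending to one, therefore,
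\[
\iint\frac{\mu(\dd y)\mu(\dd y')}{|y-y'|}\le\frac1\delta,\qquad\int(1\wedge|y|)\,\mu(\dd y)\le2\sR .
\]
The first bound implies $\mu(B(y,\varrho))^2\le2\varrho/\delta$. So on this event $\mu$ is admissible, with $\alpha=1/2$ and deterministic constants.

Condition on such a $\mu$, and put $t'=t-\delta$. Then $u(t)$ is a constant multiple of $u'(t')$, where $u'$ is a solution started from $\mu$. The constant drops out because $\int f=0$. By \eqref{eq:W} and \eqref{eq:Wmom} applied to $u'$ with $p=0$, we have $\E\log W=O_\prec(g^2)$. Thus, with $c_\e$ independent of $x$,
\[
\E\log u'(t',x)=c_\e+\log P_{t'}\mu(x)+O_\prec(g^2)=c_\e+\log\rho_t(x)+O_\prec(g^2).
\]
Theorem \ref{th:main} was proved uniformly over admissible data. It shows that the conditional law of the variable in Theorem \ref{th:wedge} is within $o(1)$ of a centered normal law with variance
\[
\int_0^{t'}\dd s\int(P_s\mu)^2(P_{t'-s}h)^2,\qquad h=f/P_{t'}\mu .
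\]
For each $s\in(0,t)$, the inner integral converges to the one in the theorem, uniformly over these $\mu$.

It remains to control small $s$. Since $\int f=0$, we have $P_{t'}h(0)=O(\sR)$. Hence $|P_{t'-s}h(z)|^2\le C((1\wedge|z|^2)+s+\sR)$. Since $\|P_s\mu\|_\infty\le C\mathsf e(s)$, the inner integral is at most $C\mathsf e(s)(s+\sR)\le C+C\sR\,\mathsf e(s)$. As $\sR\int_0^T\mathsf e\to0$, the variances converge.\qed

\section{Proof of Theorem \ref{th:crit}}\label{sec:crit}

Assume \eqref{C}. The factor $S$ is no longer close to a constant, so we use convexity in place of a Taylor expansion. By linearity we may suppose $f\ge0$ and $\int f=1$. Let $\varphi(u)=-\log u$ if $p=0$. Otherwise let $\varphi(u)=\pm u^p$, with the sign chosen to make $\varphi$ convex. For a probability measure $\nu$ on the unit ball, define
\[
\sB_s(\nu)=\int f(x)\,\varphi\Big(\int\nu(\dd y)\,u(s,x+y)\Big)\dd x .
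\]

\subsection{Proof of the uniform approximation}

Let $\bar r$ be small, with $\e^2\le\bar r$, and let $0\le r\le\bar r$. Put $\bar\lambda=\log\bar r^{-1}$ and $K=\bar\lambda^{n_0}$, where $n_0$ is chosen below. Define
\[
r_k=\sqrt{\bar r}\,K^{-2k},\qquad b_k=\E\sB_t(\chi_{r_k}),\qquad0\le k\le k_*=\lfloor\bar\lambda/(4\log K)\rfloor .
\]
For $k<k_*$ we use Section \ref{sec:loc} with $\delta=r_k/K=Kr_{k+1}$. All these scales lie in $[\bar r,\sqrt{\bar r}]$. So $\lambda\asymp\bar\lambda$, and the exponents hidden in $\lesssim$ do not depend on $n_0$.

(Step 1) Let $\pi$ be the law of $\mu(0)$ under $\Q_0$. Put $\widehat\sB=M^{-1}\sB_t(\chi_r)$ if $p\ne0$, and $\widehat\sB=\sB_t(\chi_r)+\E\log Y$ if $p=0$. We claim that
\begin{equation}\label{eq:c1}
\Big\|\widehat\sB-\int\sB_{t-\delta}(\mu)\,\pi(\dd\mu)\Big\|_1\lesssim\sqrt\delta .
\end{equation}
Proposition \ref{prop:fact} and \eqref{eq:S} give $\E_\Q|\varphi(S+\Xi)-\varphi(S)|\lesssim\delta$, so $\Xi$ can be dropped. Then apply Proposition \ref{prop:avg} to $D=Y^p\varphi(S)$. For $p=0$, also apply Corollary \ref{cor:local} to $\log Y$. This proves \eqref{eq:c1}.

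(Step 2) Fix a probability measure $\mu$ on $B(0,\sR)$ with $N=\sN_\delta(\mu)<\infty$. Call a variable \emph{negligible} if its $L^1$ norm is $\lesssim N^{1/2}K^{-1/16}$.

By Lemma \ref{lem:data}(a), each real moment of each average of $u$ appearing below is $\lesssim(1+\log N)^C$. For two such averages $X,X'$, the mean value theorem and the Cauchy--Schwarz inequality give
\[
\|\varphi(X)-\varphi(X')\|_1\lesssim(1+\log N)^C\|X-X'\|_1^{1/2}.
\]
Write $\chi=\chi_{r_k}$ and $\chi'=\chi_{r_{k+1}}$. The following differences are then negligible.
\begin{itemize}
\item $\sB_{t-\delta}(\mu)-\sB_{t-\delta}(\mu*\chi')$. Use Lemma \ref{lem:data}(c) and the bound
\[
\cE_T(\mu-\mu*\chi')\le C\int|\hat\mu(y)|^2\frac{|1-\widehat{\chi'}(y)|^2}{|y|^2}\dd y
\le C\sqrt{r_{k+1}}\int\frac{|\hat\mu(y)|^2}{|y|}\dd y\le\frac{CN}{\sqrt K}.
\]
\item $\sB_{t-\delta}(\mu*\chi'*\chi)-\sB_{t-\delta}(\chi)$. The two measures differ by at most $C\lambda K^{-1/2}$ in total variation.
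\item $\sB_{t-\delta}(\chi)-\sB_t(\chi)$. Use Lemma \ref{lem:data}(c) and $\cE_\delta(\chi)\le C/K$.
\item $\E\sB_{t-\delta}(\chi')-\E\sB_t(\chi')$. Use Lemma \ref{lem:data}(d), since $Z_{\delta,t}$ and $Z_{0,t-\delta}$ have the same law.
\end{itemize}
Jensen's inequality and a change of variables give
\[
\sB_s(\nu*\nu')\le\int(\nu'*f)(x)\,\varphi\Big(\int\nu(\dd y)\,u(s,x+y)\Big)\dd x .
\]
For $\nu'=\mu$ or $\nu'=\chi$ we have $\|\nu'*f-f\|_\infty\lesssim\bar r^{1/4}$. Up to negligible terms, therefore,
\[
\sB_t(\chi)\le\sB_{t-\delta}(\mu)\le\sB_{t-\delta}(\chi').
\]
It follows that $\|\sB_{t-\delta}(\mu)-\sB_t(\chi)\|_1\le b_{k+1}-b_k+C\bar\lambda^CN^{1/2}K^{-1/16}$. By Proposition \ref{prop:reg}, $\int N^{1/2}\dd\pi\le C$. Together with \eqref{eq:c1}, this gives
\begin{equation}\label{eq:c2}
\|\widehat\sB-\sB_t(\chi_{r_k})\|_1\le b_{k+1}-b_k+C\bar\lambda^CK^{-1/16}.
\end{equation}

(Step 3) We now choose $k$. Put $\zeta=(\log\bar\lambda)^2/\bar\lambda$.

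Suppose first that $p\ne0$. Lemma \ref{lem:data}(a) gives $\bar\lambda^{-C}\le|b_k|\le\bar\lambda^C$. Fix $n_0$ so that the last term of \eqref{eq:c2} is at most $\bar\lambda^{-2}|b_k|$. Let $d_k=\operatorname{sgn}(\varphi)\log(b_{k+1}/b_k)$. The left side of \eqref{eq:c2} is nonnegative, and the sum of the $d_k$ telescopes. Hence
\[
d_k\ge-2\bar\lambda^{-2},\qquad\sum_{k<k_*}d_k\le C\log\bar\lambda .
\]
The same holds for the numbers $d_k^{\rm flat}$ defined with $u_0\equiv1$ and $t=1$. So some $k<k_*$, independent of $r$, satisfies $|d_k|+|d_k^{\rm flat}|\le C\zeta$. For this $k$, the right side of \eqref{eq:c2} is at most $C\zeta|b_k|$, for both sets of data.

Taking expectations in the flat case gives
\[
\E[u^{\rm flat}_{\e,r}(1,0)^p]=M\,\E[u^{\rm flat}_{\e,r_k}(1,0)^p]\,(1+O(\zeta)).
\]
The constant $M$ is the same for both sets of data. Eliminating it, we obtain
\begin{equation}\label{eq:c3}
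\|\cH^p_{\e,r}-\cH^p_{\e,r_k}\|_1\le C\zeta\,\E\cH^p_{\e,r_k}\qquad(0\le r\le\bar r).
\end{equation}
Apply this first with one fixed small value $\bar r=r^\circ$. It shows that $\E\cH^p_{\e,r}\le C$ whenever $r\vee\e^2\le r^\circ$. For $\bar r\le(r^\circ)^2$ we have $r_k\le r^\circ$, so the right side of \eqref{eq:c3} is at most $C\zeta$. Comparing $r=0$ with $r=\bar r$ proves (i).

If $p=0$, then $|b_k|\le C\log\bar\lambda$, because $\E|\log X|\le\log\E\omega(X)$. Choose $k$ in the same way, with $d_k=b_{k+1}-b_k$. The right side of \eqref{eq:c2} is then at most $C\zeta$. The flat case gives
\[
\E\log u^{\rm flat}_{\e,r}(1,0)=\E\log Y+\E\log u^{\rm flat}_{\e,r_k}(1,0)+O(\zeta).
\]
Hence $\|\cH^0_{\e,r}-\cH^0_{\e,r_k}\|_1\le C\zeta$, and (i) follows as before.\qed

\subsection{Passage to the limit}

We use the following consequence of \cite[Proposition 1.5]{T}. Under \eqref{C}, the variables $Z_{0,t}(\nu,\nu')$ with $t>0$ and $\nu,\nu'\in C_c(\R^2)$ converge jointly in law to the corresponding integrals of the SHF. The parameter of the SHF is determined by $\vartheta$ and $\phi$.

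Fix $r>0$. Cut off $u_0$ outside a large ball and then mollify it. By \eqref{eq:decay} and Lemma \ref{lem:L2}, this changes $u_{\e,r}(t,x)$ by an arbitrarily small amount in $L^1$, uniformly in $\e$ and locally uniformly in $x$. By Fatou's lemma, the corresponding SHF variables are Cauchy in $L^1$. Their limit $u_{0,r}(t,x)$ is what we mean by the smoothed SHF started from $u_0$. We obtain $u_{\e,r}\Rightarrow u_{0,r}$ in finite-dimensional distributions.

The map $x\mapsto u_{\e,r}(t,x)$ is locally Lipschitz in $L^1$, and its real moments are bounded, both uniformly in $\e$. So the renormalization constants converge. Approximation by Riemann sums then gives $\cH^p_{\e,r}\Rightarrow\cH^p_{0,r}$, jointly in all parameters and with convergence of the means.

By (i) and Fatou's lemma, $\cH^p_{0,r}$ is Cauchy in $L^1$ as $r\to0$. Using (i) again, $\cH^p_{\e,0}$ converges in law to its limit $\cH^p$, and the means converge. This proves (ii).

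For (iii), take $\vartheta_n\to-\infty$. For each fixed $n$, $\theta_\e\to-\vartheta_n$ as $\e\to0$. So we can choose $\e_n\to0$ such that \eqref{Q} holds along this sequence and the laws of
\[
g^{-1}\big(\cH^p_{\e_n,0}-\E\cH^p_{\e_n,0}\big)\qquad\text{and}\qquad\sqrt{|\vartheta_n|/2\pi}\,\big(\cH^p-\E\cH^p\big)
\]
are within L\'evy distance $1/n$. Corollary \ref{cor:EW} identifies the limit.\qed

\end{document}
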